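\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,times,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\numberwithin{equation}{section}

\DeclareMathOperator{\cw}{cw}
\DeclareMathOperator{\lcw}{lcw}
\DeclareMathOperator{\nw}{nw}
\DeclareMathOperator{\rank}{rank}

\newcommand{\F}{\mathbb{F}}
\newcommand{\sn}[1]{\langle #1\rangle}
\newcommand{\Cover}{\mathsf{Cover}}
\newcommand{\Solve}{\mathsf{Solve}}
\newcommand{\Finish}{\mathsf{Finish}}

\title[Approximating Clique-Width]{Approximating Clique-Width in
  Polynomial Time Without an Exponential Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Many hard problems on graphs can be solved efficiently from an
  expression that witnesses small clique-width. However, the known
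  ways to find such an expression for an $n$-vertex graph of
  clique-width $k$ use either a number of labels or an amount of time
  that is exponential in $k$. We show that both can be avoided at
  once. We give a deterministic algorithm that finds an expression
  with $2^{O(\log^3 k)}$ labels in time $n^{O(1)}$, where the exponent
  does not depend on $k$. We also show that, for each fixed
  $\delta\in(0,1]$, an expression with $k^{O(1/\delta)}$ labels can be
  found in time $n^{O(k^\delta\log n)}$. The algorithms combine
  partial vertex orderings by taking unions, and they use a matroid
  connectivity function to limit the loss that this causes.
\end{abstract}

\maketitle

\section{Introduction}\label{section:introduction}

A standard measure of the structural complexity of a possibly dense
graph $G$ is its \emph{clique-width} \cite{CER,CO}. A
\emph{$k$-expression} builds a graph whose vertices have labels in
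$\{1,2,\ldots,k\}$ by four operations: creating a labeled vertex,
taking a disjoint union, adding all edges between the vertices with
two given distinct labels, and changing all occurrences of one label
to another. The clique-width, $\cw(G)$, is the least $k$ for which $G$
has a $k$-expression. For fixed $k$, each problem that can be stated
in monadic second-order logic with quantification over vertex sets can
be solved in linear time from a $k$-expression \cite{CMR}. Thus, one
wants to find expressions with few labels.

Fellows, Rosamond, Rotics, and Szeider \cite{FRRS} proved that
computing $\cw(G)$ is NP-hard, and Bonnet \cite{Bonnet} recently
showed the same for approximating it within any constant factor. Three
kinds of approximation are known for an $n$-vertex graph of
clique-width $k$. Johansson \cite{Joh} obtained $O(k\log n)$ labels in
time $n^{O(k)}$. Oum and Seymour \cite{OS} obtained $2^{3k+2}-1$
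labels in time $2^{O(k)}n^{O(1)}$. Most recently, $2k$ labels were
obtained in time $2^{O(k^{10})}n^2$ in \cite{FPT}. Since $n$ labels
always suffice, running the second algorithm only for $k\leq\log n$
gives $2^{O(k)}$ labels in polynomial time. For tree-width, by
contrast, width $O(k\sqrt{\log k})$ can be achieved in polynomial time
\cite{FHL}. As far as we know, it has been open whether any
polynomial-time algorithm for clique-width can guarantee $2^{o(k)}$
labels.

The exponential loss in \cite{OS} comes from passing through
rank-width. A set $X$ of vertices needs one label for each distinct
row of the adjacency matrix between $X$ and its complement, while
rank-width records only the rank of that matrix. For example, consider
the incidence graph between an $r$-element set and the family $X$ of
all of its subsets. The matrix has rank $r$, and the complement of $X$
needs $r$ labels, but $X$ needs $2^r$. The number of distinct rows is
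neither symmetric nor submodular, and by a result of Corneil and
Rotics \cite{CR}, clique-width can indeed be exponential in
rank-width. So better algorithms for rank-width cannot, by themselves,
remove the loss.

We show that $2^{O(\log^3k)}$ labels can be achieved in polynomial
time (Theorem \ref{thm:main}). With more time, the same method gives
fewer labels: $2^{O(\log^2k)}$ labels in quasi-polynomial time, and
$k^{O(1/\delta)}$ labels in time $n^{O(k^\delta\log n)}$ (Theorem
\ref{thm:tradeoff}). We use \cite{FPT} only when
$k\leq(\log n)^{1/10}$. Without it, our polynomial-time algorithm
gives $2^{O(\log^3(k\log n))}$ labels.

The proof has two parts. First, if a set of vertices is joined to the
rest of the graph by a matrix of small rank, then work done inside the
set can help the rest of the graph only a few times, since each time
some dimension drops. So the union of a few partial solutions inside
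the set is as helpful as all of them together. Taking such a union
multiplies the number of labels by a polynomial in the rank, which is
too costly to do at all $\log n$ levels of a recursion. Second, we use
a matroid connectivity function to measure how a partial solution cuts
through a set. After about $\log k\,\log\log n$ levels, this measure
is zero. The partial solution is then a union of blocks that we can
compute, and the number of labels that it leaves in use can be bounded
without reference to the deeper levels.

We do not determine whether $k^{O(1)}$ labels can be achieved in
polynomial time. That question remains open.

Section \ref{section:background} reduces the problem to finding a
vertex ordering and constructs an auxiliary ordering of small
cut-rank. The procedures that we combine, and three ways to build
them, are the subject of Section \ref{section:solvers}. Section
\ref{section:intervals} treats the connectivity function. The
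algorithm is given and analyzed in Section \ref{section:linear}, and
the results on clique-width are deduced in Section
\ref{section:cliquewidth}.

Throughout, $G$ is a simple graph with vertex set $V$, where
$n=|V|\geq4$, and $A$ is its adjacency matrix over
$\F=\mathrm{GF}(2)$. We write $A[X,Y]$ for the submatrix with rows $X$
and columns $Y$, and $A_X$ for $A[X,V]$. For any matrix $B$, the span
of the columns indexed by a set $W$ is denoted by $B\sn{W}$.
Logarithms have base $2$ unless another base is shown, and $[s]$ is
$\{1,2,\ldots,s\}$. All algorithms are deterministic.

\section{Background}\label{section:background}

\subsection{Expressions and orderings}

For $X\subseteq V$, let $\mu(X)$ be the number of distinct sets
$N(v)-X$ with $v\in X$. This function is subadditive, that is,
$\mu(X\cup Y)\leq\mu(X)+\mu(Y)$. The \emph{cost} of an ordering of $V$
is the maximum of $\mu$ over its prefixes. The least cost of an
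ordering is Gurski's \emph{neighborhood-width}, $\nw(G)$ \cite{Gur}.
An expression is \emph{linear} if each disjoint union adds a single
vertex, and the least number of labels in a linear expression is the
\emph{linear clique-width}, $\lcw(G)$. The next two lemmas are
standard.

\begin{lemma}\label{lem:heavy}
  Consider a rooted binary tree with leaf set $V$, and identify each
  node with the set of leaves below it. Order $V$ by listing, at each
  node, a largest child first. Then each prefix is a union of at most
  $\log n$ nodes.
\end{lemma}

\begin{proof}
  The set $V$ is a node. Any other prefix consists of the leaves that
  precede some leaf $v$, so it is the union of the first children at
  those nodes where the path from the root to $v$ enters the second
  child. Each such step at least halves the size of the node.
\end{proof}

\begin{lemma}\label{lem:nw}
  We have $\nw(G)\leq\lcw(G)$ and $\nw(G)\leq\cw(G)\log n$. From an
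  ordering of cost $p$, a linear $(p+1)$-expression can be found in
  polynomial time.
\end{lemma}

\begin{proof}
  If $X$ is the vertex set of a subexpression of a $k$-expression,
  then vertices with the same label have the same neighbors outside
  $X$, so $\mu(X)\leq k$. This gives the first inequality and, with
  Lemma \ref{lem:heavy}, the second. Given an ordering, build its
  prefixes $X$ in turn, with one label for each set $N(v)-X$. The next
  vertex is adjacent to all or none of the vertices with each label.
  Give it an unused label, add its edges to $X$, and then merge labels
  as needed.
\end{proof}

For very small clique-width, we use the main result of \cite{FPT}.

\begin{thm}\label{thm:fpt}
  Given $G$ and a positive integer $k$, in time $2^{O(k^{10})}n^2$ one
  can either find a $2k$-expression for $G$ or conclude that
  $\cw(G)>k$.
\end{thm}

\subsection{Cut-rank}

For $X\subseteq S\subseteq V$, let $\rho_S(X)=\rank A[X,S-X]$, and let
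$\rho=\rho_V$. Each function $\rho_S$ is symmetric and submodular
\cite{OS}. Also, $\rho(X)\leq\mu(X)$.

We need an ordering whose prefixes have small cut-rank. The splitting
step in the next proof is that of Oum and Seymour \cite{OS}. To carry
it out in polynomial time, we find a sparse cut by subtracting a
signed modular function, as Svitkina and Fleischer \cite{SF} do, with
the rows of a Hadamard matrix in place of random signs.

\begin{lemma}\label{lem:order}
  Given $G$ and $k\in[n]$, in polynomial time one can either conclude
  that $\nw(G)>k$ or find an ordering of $V$ in which each prefix $X$
  has $\rho(X)\leq 8k^2\log n$.
\end{lemma}

\begin{proof}
  Let $K$ be the power of $2$ with $4k^2\leq K<8k^2$. By Lemma
  \ref{lem:heavy}, it suffices to show how to split any set $X$ with
  $|X|\geq2$ and $\rho(X)\leq K$ into two nonempty sets of cut-rank at
  most $K$. If $\rho(X)<K$, then split off any one vertex.

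  Assume that $\rho(X)=K$. Choose $T\subseteq V-X$ with $|T|=K$ so
  that the columns of $A[X,T]$ are independent. Take the
  Sylvester--Hadamard matrix with columns indexed by $T$, and regard
  each of its $K-1$ nonconstant rows $\omega$ as a weighting of $V$
  that is zero outside $T$. Thus, $\omega(V)=0$. For each $\omega$,
  minimize the submodular function $\rho(Z)-\omega(Z)$, which takes
  polynomial time \cite{Sch}.

  We claim that if $\nw(G)\leq k$, then some minimum is negative.
  Indeed, some prefix $Y$ of an optimal ordering has $|Y\cap T|=K/2$
  and $\rho(Y)\leq k$. By orthogonality,
  $$\sum_\omega\omega(Y)^2=K^2/2-K^2/4=K^2/4,$$
  so some $\omega$ has $|\omega(Y)|>\sqrt K/2\geq k$. Either $Y$ or
  $V-Y$ proves the claim.

  So we may assume that we have found $Z$ and $\omega$ with
  $\rho(Z)<\omega(Z)$. Since $\omega(V)=0$, this gives
  $\rho(Z)<\min\{|T\cap Z|,|T-Z|\}$. Now
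  $\rho(X\cup Z)\geq|T-Z|>\rho(Z)$, so submodularity gives
  $\rho(X\cap Z)<K$. Replacing $Z$ by its complement gives
  $\rho(X-Z)<K$. Neither set is $X$, so this is the required split.
\end{proof}

\section{Contexts and solvers}\label{section:solvers}

Fix $k\in[n]$. When we work inside a subset $S$ of $V$, the vertices
outside $S$ that have not yet been placed still distinguish vertices
of $S$. Only the span of their columns matters, which leads to the
following definition.

\begin{dfn}\label{def:context}
  A \emph{context} on $S$ is a subspace $\Gamma$ of $\F^S$. For
  $X\subseteq S$, two vertices of $X$ are in the same \emph{class} of
  $X$ if each function in $\Gamma+A_S\sn{S-X}$ has the same value on
  both. The number of classes is $\mu_\Gamma(X)$. The \emph{cost in
    $\Gamma$} of an ordering of $X$ is the maximum of $\mu_\Gamma$
  over its prefixes, and $X$ is \emph{reachable in $\Gamma$} if it has
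  an ordering of cost at most $k$. For $R,X\subseteq S$, the context
  \emph{induced} on $R$ is
  $$\Gamma_{R,X}=\Gamma|_R+A_R\sn{S-(R\cup X)}.$$
\end{dfn}

Thus, $\nw(G)\leq k$ if and only if $V$ is reachable in the zero
context on $V$. Vertices in the same class of $X$ are in the same
class of each superset of $X$, so $\mu_\Gamma$ is subadditive. To
\emph{append} an ordering of $W$ to an ordering of $X$ is to list $X$
and then $W-X$, each in the given order.

\begin{lemma}\label{lem:context}
  Let $R,X,Y\subseteq S$, let $\Gamma$ be a context on $S$, and let
  $\Delta$ be a context on $R$.
  \begin{enumerate}
  \item If $\Gamma_{R,X}\subseteq\Delta$ and $W\subseteq R$, then $W$
    meets at most $\mu_\Delta(W)$ classes of $X\cup W$. Thus, when an
    ordering of $W$ of cost $p$ in $\Delta$ is appended to an ordering
    of $X$, each new prefix has at most $\mu_\Gamma(X)+p$ classes.
  \item If $\Delta\subseteq\Gamma_{R,Y}$ and $Y$ is reachable in
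    $\Gamma$, then $Y\cap R$ is reachable in $\Delta$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  In (1), the restriction of $\Gamma+A_S\sn{S-(X\cup W)}$ to $R$ is
  contained in $\Delta+A_R\sn{R-W}$. This gives the first assertion,
  and applying it to the prefixes of $W$ gives the second. In (2), for
  each $Y_0\subseteq Y$, the restriction of $\Gamma+A_S\sn{S-Y_0}$ to
  $R$ contains $\Delta+A_R\sn{R-Y_0}$, so
  $\mu_\Delta(Y_0\cap R)\leq\mu_\Gamma(Y_0)$.
\end{proof}

Let $B$ be a matrix with columns indexed by $S$. For $X,Y\subseteq S$,
we say that $X$ \emph{dominates} $Y$ with respect to $B$ if
$B\sn{S-X}\subseteq B\sn{S-Y}$. When the rows of $B$ come from
vertices outside $S$, this says that placing $X$ helps those vertices
at least as much as placing $Y$ does. Domination is transitive, and
each set dominates its subsets. Also,
\begin{equation}\label{eq:drop}
  \dim B\sn{S-(X\cup Y)}<\dim B\sn{S-X}
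  \quad\text{if $X$ does not dominate $Y$,}
\end{equation}
since the space on the left is contained in $B\sn{S-X}\cap B\sn{S-Y}$.

\begin{dfn}\label{def:solver}
  Let $\mathcal{A}$ be a family of subsets of $S$. Given contexts
  $\Gamma$ and $\Gamma'$ on $S$, a pair $(Y,Y')$ is \emph{feasible} if
  $Y\subseteq Y'\in\mathcal{A}$, the set $Y$ is reachable in $\Gamma$,
  and $Y'$ is reachable in $\Gamma'$. An \emph{$(a,b,p)$-solver for
    $(S,\mathcal{A},B)$} is a procedure that, on any input
  $(\Gamma,\Gamma')$, returns sets $P\subseteq P'\subseteq S$ and an
  ordering of each, such that
  \begin{itemize}
  \item[(S1)] $\mu_\Gamma(P)\leq a$ and $\mu_{\Gamma'}(P')\leq b$,
  \item[(S2)] the orderings of $P$ and $P'$ have cost at most $p$ in
    $\Gamma$ and $\Gamma'$, respectively, and
  \item[(S3)] $P$ dominates $Y$ with respect to $B$ for every feasible
    pair $(Y,Y')$.
  \end{itemize}
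\end{dfn}

One can think of $P$ as the work that the rest of the graph needs now,
and of $P'$ as a way to complete that work later, in the context
$\Gamma'$, so that few classes remain. We do not require any relation
between $\Gamma$ and $\Gamma'$, or between the two orderings, and $P'$
need not be in $\mathcal{A}$. A solver for $\mathcal{A}$ is also a
solver for each subfamily of $\mathcal{A}$.

We give three constructions of solvers. In each, $D$ is a positive
integer, and the work done outside the stated calls is polynomial in
$n$, in $D$, and in the number of calls, provided that contexts and
row spaces are given by bases.

\begin{lemma}\label{lem:union}
  Assume that $\rank B\leq D$. From $(a,b,p)$-solvers for
  $(S,\mathcal{A}_i,B)$, for $i\in[t]$, we get a
  $\bigl(Da,Db,p+D(a+b)\bigr)$-solver for
  $(S,\mathcal{A}_1\cup\cdots\cup\mathcal{A}_t,B)$ that calls each of
  them once.
\end{lemma}

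\begin{proof}
  Let the $i$th solver return $(P_i,P'_i)$. Start with
  $P=P'=\emptyset$. While $P$ does not dominate some $P_i$, append
  $P_i$ to $P$ and $P'_i$ to $P'$. By (\ref{eq:drop}), this happens at
  most $D$ times. Property (S3) follows from transitivity, and (S1)
  and (S2) follow from subadditivity.
\end{proof}

The second construction combines solvers for the parts of a partition.
It nests one fixed-point iteration inside another, in the manner that
is familiar from the $\mu$-calculus \cite{EL}.

\begin{lemma}\label{lem:product}
  Let $R_1,\ldots,R_s$ partition $S$. Let $B_i$ be obtained by
  stacking the columns of $B$ indexed by $R_i$ on top of
  $A[S-R_i,R_i]$, and assume that $\rank B_i\leq D$. Given
  $(a,b,p)$-solvers for $(R_i,\mathcal{A}_i,B_i)$, for $i\in[s]$, let
  $$\mathcal{A}=\{Y\subseteq S\,:\,Y\cap R_i\in\mathcal{A}_i
  \text{ for all }i\in[s]\}.$$
  There is an $(sDa,\,2sDb,\,p+sDa+2sDb)$-solver for
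  $(S,\mathcal{A},B)$ that makes at most $s(sD+2)^2$ calls to the
  given solvers.
\end{lemma}

\begin{proof}
  Write $X\succeq Y$ if $X\cap R_i$ dominates $Y\cap R_i$ with respect
  to $B_i$ for all $i$. By the choice of the rows of $B_i$, this
  implies that $X$ dominates $Y$ with respect to $B$, and that
  \begin{equation}\label{eq:induced}
    \Theta_{R_i,X}\subseteq\Theta_{R_i,Y}
    \quad\text{for each context $\Theta$ on $S$ and each $i\in[s]$.}
  \end{equation}

  For a context $\Theta$ on $S$ and contexts $\Delta_i$ on $R_i$, a
  \emph{saturation in $\Theta$} proceeds as follows. Start with
  $X=\emptyset$. In each round, for each $i$, call the $i$th solver on
  $(\Theta_{R_i,X},\Delta_i)$ to get $(P_i,P'_i)$. If $X\cap R_i$
  dominates $P_i$ for all $i$, then return $X$. Otherwise, pick one
  $i$ for which this fails, \emph{record} $(P_i,P'_i)$, append $P_i$
  to $X$, and start a new round. By (\ref{eq:drop}), at most $sD$
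  pairs are recorded. By Lemma \ref{lem:context}, the set $X$ that is
  returned has $\mu_\Theta(X)\leq sDa$, and its ordering has cost at
  most $p+sDa$ in $\Theta$.

  We claim that $X\succeq Y$ whenever $Y$ is reachable in $\Theta$ and
  is contained in a set $Y'\in\mathcal{A}$ for which each $Y'\cap R_i$
  is reachable in $\Delta_i$. Induct on the prefixes of an ordering of
  $Y$ of cost at most $k$. Clearly $X\succeq\emptyset$. Assume that
  $X\succeq Y_0$ and that the next prefix is $Y_1=Y_0\cup\{v\}$, with
  $v\in R_i$. By (\ref{eq:induced}),
  $$\Theta_{R_i,X}\subseteq\Theta_{R_i,Y_0}=\Theta_{R_i,Y_1},$$
  so $Y_1\cap R_i$ is reachable in $\Theta_{R_i,X}$ by Lemma
  \ref{lem:context}. Thus, $(Y_1\cap R_i,Y'\cap R_i)$ is feasible for
  the call to the $i$th solver in the last round. The set $P_i$ from
  that call dominates $Y_1\cap R_i$ and is dominated by $X\cap R_i$.
  So $X\succeq Y_1$, which proves the claim.

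  Now let $(\Gamma,\Gamma')$ be the input. Start with
  $\Delta_i=\Gamma'|_{R_i}$. Saturate in $\Gamma'$ to get a set $X'$.
  If
  \begin{equation}\label{eq:stable}
    \Gamma'_{R_i,X'}\subseteq\Delta_i\quad\text{for all }i\in[s],
  \end{equation}
  then stop. Otherwise, replace each $\Delta_i$ by
  $\Delta_i+\Gamma'_{R_i,X'}$ and saturate again from the empty set.
  Since $\rank A[R_i,S-R_i]\leq D$, the dimension of each $\Delta_i$
  grows by at most $D$ in total, so there are at most $sD+1$
  saturations.

  Let $Y'\in\mathcal{A}$ be reachable in $\Gamma'$. We show that the
  inclusions $\Delta_i\subseteq\Gamma'_{R_i,Y'}$ hold throughout. They
  hold at the start. While they hold, each $Y'\cap R_i$ is reachable
  in $\Delta_i$ by Lemma \ref{lem:context}, so the claim gives
  $X'\succeq Y'$. By (\ref{eq:induced}), the update therefore
  preserves them.

  With the final contexts $\Delta_i$, saturate once more, this time in
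  $\Gamma$, and let $P$ be the result. The claim gives $P\succeq Y$
  for each feasible pair $(Y,Y')$, so (S3) holds. Let $P'$ be the
  union of the second sets of the pairs that were recorded in the last
  two saturations. There are at most $2sD$ such sets, and
  $P\cup X'\subseteq P'$. Order $P'$ by appending these sets, one at a
  time, to $X'$. By (\ref{eq:stable}), we have
  $\Gamma'_{R_i,W}\subseteq\Delta_i$ for all $W\supseteq X'$. So Lemma
  \ref{lem:context} shows that this ordering has cost at most
  $p+sDa+2sDb$ in $\Gamma'$, and that each of these sets meets at most
  $b$ classes of $P'$. Since they cover $P'$, we get
  $\mu_{\Gamma'}(P')\leq2sDb$.
\end{proof}

The third construction uses two simpler kinds of procedure, each of
which takes one context $\Gamma$ on $S$ as input.
\begin{itemize}
\item A \emph{$(\beta,p)$-cover routine for $(S,B)$} returns a set $X$
  with $\mu_\Gamma(X)\leq\beta$ that dominates every set that is
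  reachable in $\Gamma$, along with an ordering of $X$ of cost at most
  $p$.
\item A \emph{$p$-finishing routine for $S$} returns an ordering of
  $S$. If $S$ is reachable in $\Gamma$, then this ordering must have
  cost at most $p$.
\end{itemize}
When $Z\subseteq S$, we write $(Z,B)$ with the understanding that only
the columns indexed by $Z$ are kept. What matters most in the next
lemma is that $b_0$ depends on neither $\beta$ nor $p$.

\begin{lemma}\label{lem:blocks}
  Let $R$ be partitioned into blocks, and let $\mathcal{A}$ be the
  family of unions of blocks. Let $E$ be an $R\times R$ matrix that
  agrees with $A$ on all pairs of vertices in different blocks. Let
  $B$ have columns indexed by $R$, and assume that the matrix $B^+$
  obtained by stacking $B$ on $E$ has rank at most $D$. Assume that we
  have $(\beta,p)$-cover routines for $(Z,B)$ and $(Z,E)$ for each
  $Z\in\mathcal{A}$, and a $p$-finishing routine for each block. Set
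  $b_0=k(k+1)D$. There is a $(\beta,\,b_0,\,p+\beta+b_0)$-solver for
  $(R,\mathcal{A},B)$ that makes at most $D+2$ calls to cover routines
  and at most $D+1$ calls to each finishing routine.
\end{lemma}

\begin{proof}
  Let $(\Gamma,\Gamma')$ be the input. A subset of $Z$ has the same
  classes in $\Gamma$ as in $\Gamma_{Z,\emptyset}$, and domination
  within $Z$ implies domination within $R$. So a cover routine for
  $Z$, called on $\Gamma_{Z,\emptyset}$, returns a subset of $Z$ that
  dominates, in $R$, each subset of $Z$ that is reachable in $\Gamma$.
  The same holds for $\Gamma'$.

  We maintain a set $Z\in\mathcal{A}$ and a context $\Theta$ with
  $\Gamma'\subseteq\Theta\subseteq\Gamma'+E\sn{R}$, starting with
  $Z=R$ and $\Theta=\Gamma'$. Two vertices of $R$ have the same
  \emph{type} if each function in $\Theta$ has the same value on both.
  Call a feasible pair $(Y,Y')$ \emph{current} if $Y'\subseteq Z$ and
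  $\Theta\subseteq\Gamma'+E\sn{R-Y'}$. We preserve the following
  property, which holds at the start.
  \begin{itemize}
  \item[($*$)] The first set of each feasible pair is dominated, with
    respect to $B$, by the first set of some current pair.
  \end{itemize}
  Let $(Y,Y')$ be current. Since $E$ and $A$ agree on
  $Y'\times(R-Y')$, vertices in the same class of $Y'$ in $\Gamma'$
  have the same type, so at most $k$ types occur in $Y'$. Likewise,
  each block $C\subseteq Y'$ has $\Theta|_C\subseteq\Gamma'_{C,Y'}$,
  and so is reachable in $\Theta|_C$ by Lemma \ref{lem:context}. Each
  round of the procedure has three steps.

  \emph{Step 1.} For each block $C\subseteq Z$, call its finishing
  routine on $\Theta|_C$. Remove $C$ from $Z$ if the resulting
  ordering has cost more than $p$, or if more than $k$ types occur in
  $C$. By the remarks above, current pairs remain current.

  \emph{Step 2.} Let $Z_0=\emptyset$ and $\mathcal{T}_0=\emptyset$.
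  For $i=1,\ldots,k+1$, in turn,
  \begin{itemize}
  \item choose $T_i\subseteq Z-Z_{i-1}$ that indexes a basis of
    $B^+\sn{Z-Z_{i-1}}$,
  \item let $\mathcal{T}_i$ be the set of types that occur in the
    blocks that meet $T_1\cup\cdots\cup T_i$, and
  \item let $Z_i$ be the union of the blocks in $Z$ all of whose types
    are in $\mathcal{T}_i$.
  \end{itemize}
  Then replace $Z$ by $Z_{k+1}$. Since $|T_i|\leq D$, at most $b_0$
  types occur in $Z_{k+1}$.

  To see that ($*$) is preserved, let $(Y,Y')$ be current before this
  step. If $Y'$ meets $T_i$, then it contains a block that meets $T_i$
  and is not contained in $Z_{i-1}$, so some type in
  $\mathcal{T}_i-\mathcal{T}_{i-1}$ occurs in $Y'$. At most $k$ types
  occur in $Y'$, so $Y'\cap T_i=\emptyset$ for some $i\in[k+1]$. Fix
  such an $i$ and let $W\subseteq Y'$. Each column of $B^+$ indexed by
  $W-Z_{i-1}$ is a linear combination of those indexed by $T_i$, and
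  $T_i\subseteq R-W$. This has two consequences. First,
  $W\cap Z_{i-1}$ dominates $W$ with respect to $B$. Second, since $E$
  and $A$ agree on $Z_{i-1}\times(R-Z_{i-1})$, we have
  $$A_{Z_{i-1}}\sn{W-Z_{i-1}}\subseteq A_{Z_{i-1}}\sn{R-W},$$
  so, in any context on $R$, the set $W\cap Z_{i-1}$ has no more
  classes than $W$ has. Apply this to the prefixes of the orderings
  that show that $Y$ and $Y'$ are reachable. It follows that
  $(Y\cap Z_{i-1},Y'\cap Z_{i-1})$ is feasible and that its first set
  dominates $Y$. Since $Y'\cap Z_{i-1}$ is contained in both $Y'$ and
  $Z_{k+1}$, this pair is current after the step.

  \emph{Step 3.} Call the cover routine for $(Z,E)$ on
  $\Gamma'_{Z,\emptyset}$ to get $X\subseteq Z$. If
  $E\sn{R-X}\subseteq\Theta$, then stop. Otherwise, replace $\Theta$
  by $\Theta+E\sn{R-X}$ and start a new round. For each current pair
  $(Y,Y')$, we have $E\sn{R-X}\subseteq E\sn{R-Y'}$, so the pair
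  remains current.

  Since $\rank E\leq D$, there are at most $D+1$ rounds. After the
  last one, set $P'=Z$, and get $P\subseteq Z$ by calling the cover
  routine for $(Z,B)$ on $\Gamma_{Z,\emptyset}$. The set $P$ dominates
  the first set of each current pair, so (S3) follows from ($*$). The
  required bounds for $P$ come from the cover routine.

  It remains to order $Z$. Start with the ordering of $X$, and append
  the blocks in $Z$ one at a time, using the orderings from Step 1 of
  the last round. Each new prefix has the form $X\cup W\cup C_0$,
  where $W$ is the union of the blocks that have been completed and
  $C_0$ is a prefix of the next block $C$. The set $X$ meets at most
  $\beta$ classes of this prefix. For a vertex $v$ outside the prefix,
  the column of $A$ indexed by $v$ agrees on $W$ with that of $E$,
  which is in $\Theta$. Thus, vertices of $W$ of the same type are in
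  the same class, so $W$ meets at most $b_0$ classes. Similarly,
  $\Gamma'_{C,X\cup W}\subseteq\Theta|_C$, so $C_0$ meets at most $p$
  classes by Lemma \ref{lem:context}. Hence the cost is at most
  $p+\beta+b_0$. Taking $W=Z$ gives $\mu_{\Gamma'}(Z)\leq b_0$.
\end{proof}

\section{Connectivity in an interval}\label{section:intervals}

Set $J=\lceil\log n\rceil$ and $h=8k^2J$. In this section and the
next, we assume that Lemma \ref{lem:order} has produced an ordering of
$V$ whose prefixes have cut-rank at most $h$. We call it the
\emph{reference order}. It may have no relation to any ordering of
small cost.

Fix $S\subseteq V$. An \emph{interval} is a nonempty set $R$ of
elements of $S$ that are consecutive in the restriction of the
reference order to $S$. Let $R^-$ and $R^+$ be the sets of elements of
$S$ before and after $R$. Both $\rho_S(R^-)$ and $\rho_S(R^+)$ are at
most $h$, so
\begin{equation}\label{eq:boundary}
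  \rank A[S-R,R]\leq2h.
\end{equation}

We use the standard representation of cut-rank by subspaces (see
\cite{JKO}). For $v\in S$, let $e_v$ be the corresponding unit vector
in $\F^S$, and let $a_v$ be the column of $A[S,S]$ indexed by $v$. For
$X\subseteq S$, identify $\F^X$ with the span of $\{e_v:v\in X\}$, and
let $U_X$ be the span of $\{e_v,a_v:v\in X\}$. Thus,
$\dim U_X=|X|+\rho_S(X)$. For an interval $R$, let a bar denote the
image in $\F^S/U_{R^-}$, and, for $Y\subseteq S$, set
$$\lambda_R(Y)=\dim\bigl(\overline{U}_{R\cap Y}\cap
\overline{U}_{R-Y}\bigr).$$
Equivalently,
\begin{equation}\label{eq:lambda}
  \lambda_R(Y)=\rho_S\bigl(R^-\cup(R\cap Y)\bigr)
  +\rho_S\bigl(R^-\cup(R-Y)\bigr)-\rho_S(R^-)-\rho_S(R^-\cup R).
\end{equation}
This nonnegative integer depends only on $R\cap Y$. It is zero if
$|R|=1$, and $\lambda_S(Y)=2\rho_S(Y)$. Let
$$\mathcal{A}(R,c)=\{Y\subseteq R\,:\,\lambda_R(Y)\leq c\}.$$

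\begin{lemma}\label{lem:superadd}
  If an interval $R$ is partitioned into intervals $R_1,\ldots,R_s$,
  then
  $$\lambda_{R_1}(Y)+\cdots+\lambda_{R_s}(Y)\leq\lambda_R(Y).$$
  In particular, $\lambda_I(Y)\leq\lambda_R(Y)$ for each interval
  $I\subseteq R$.
\end{lemma}

\begin{proof}
  It suffices to treat the case $s=2$, with $R_1$ before $R_2$. Thus,
  $R_1^-=R^-$ and $R_2^-=R^-\cup R_1$. For $W\in\{Y,S-Y\}$,
  submodularity gives
  $$\rho_S\bigl(R_1^-\cup(R_1\cap W)\bigr)
  +\rho_S\bigl(R_2^-\cup(R_2\cap W)\bigr)
  \leq\rho_S\bigl(R^-\cup(R\cap W)\bigr)+\rho_S(R_2^-).$$
  Add these two inequalities and use Equation (\ref{eq:lambda}).
\end{proof}

Next we show that Lemma \ref{lem:blocks} applies to
$\mathcal{A}(R,0)$.

\begin{lemma}\label{lem:zero}
  For an interval $R$, in polynomial time one can find
  \begin{enumerate}
  \item a partition of $R$ into blocks for which $\mathcal{A}(R,0)$ is
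    the family of unions of blocks, and
  \item an $R\times R$ matrix $E$ of rank at most $2h$ that agrees
    with $A$ on all pairs of vertices in different blocks.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $M$ be the vector matroid on the $2|R|$ vectors $\overline{e}_v$
  and $\overline{a}_v$, for $v\in R$. For $Y\subseteq R$, we have
  $\lambda_R(Y)=0$ if and only if the vectors indexed by $Y$ form a
  separator of $M$, that is, a union of connected components of $M$
  (see \cite[Chapter 4]{Oxley}). For the blocks, take the finest
  partition of $R$ for which each component of $M$ is indexed by
  vertices of a single block. This proves (1). It also shows that
  $\overline{U}_R$ is the direct sum of the spaces $\overline{U}_C$,
  over all blocks $C$. Let $\pi_C:\overline{U}_R\to\overline{U}_C$ be
  the projection. Choose a linear map
  $\theta_C:\overline{U}_C\to\F^C$ with
  $\theta_C(\overline{x})-x\in U_{R^-}$ for all $x\in\F^C$.

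  For $v\in R$, let $x_{C,v}\in\F^C$ and $y_v\in\F^{R^+}$ be the parts
  of $a_v$ that are supported on $C$ and on $R^+$. Since
  $\F^{R^-}\subseteq U_{R^-}$, we have
  $$\overline{y}_v=\overline{a}_v+\sum_C\overline{x}_{C,v}.$$
  Thus, $\overline{y}_v\in\overline{U}_R$, and
  $\pi_C(\overline{y}_v)=\overline{x}_{C,v}$ when $v\notin C$. In that
  case, the vector
  $d_{C,v}=x_{C,v}-\theta_C(\pi_C(\overline{y}_v))$ is in
  $\F^C\cap U_{R^-}$. Define the column of $E$ indexed by $v$ to be
  $$\sum_C\theta_C(\pi_C(\overline{y}_v))
  +\sum_{C\,:\,v\notin C}d_{C,v}.$$
  On each block $C$ with $v\notin C$, this equals $x_{C,v}$, as
  required. The first sum is a linear function of $y_v$, and the
  vectors $y_v$ span a space of dimension $\rank A[R^+,R]\leq h$. The
  second sum is in $\F^R\cap U_{R^-}$. This subspace of $U_{R^-}$
  meets $\F^{R^-}$ trivially, so its dimension is at most
  $\rho_S(R^-)\leq h$. Hence $\rank E\leq2h$.
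\end{proof}

\section{Linear clique-width}\label{section:linear}

Set $D=2h(J+2)$, and note that $D\geq128$. We define three mutually
recursive procedures. The first two will be a finishing routine and a
cover routine, and the third will be a solver.

The procedure $\Finish(S)$, on input $\Gamma$, returns the only
ordering of $S$ if $|S|=1$. Otherwise, it splits $S$ into intervals
$R_1$ and $R_2$ whose sizes differ by at most one. Let $B$ be obtained
from $A[S,S]$ by replacing $A[R_1,R_1]$ and $A[R_2,R_2]$ by zero
matrices, so $\rank B\leq2h$. The procedure calls $\Cover(S,B)$ on
$\Gamma$. To the resulting ordering it appends those that
$\Finish(R_1)$ and $\Finish(R_2)$ return on $\Gamma|_{R_1}$ and
$\Gamma|_{R_2}$.

The procedure $\Cover(S,B)$, on input $\Gamma$, runs $\Solve(S,2k,D)$
on $(\Gamma,\Gamma)$ and returns the second set, with its ordering. If
$S=\emptyset$, then the result is $\emptyset$ and no call is needed.

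The procedure $\Solve(R,c,w)$ is defined relative to the set $S$ and
the matrix $B$ of the nearest enclosing call to $\Cover$. Here $R$ is
an interval of $S$, and $c\geq0$ and $w\geq D$ are integers. Let $B_R$
be obtained by stacking the columns of $B$ indexed by $R$ on top of
$A[S-R,R]$. The procedure is to be a solver for
$(R,\mathcal{A}(R,c),B_R)$, and it has three cases.
\begin{itemize}
\item[(C1)] If $|R|=1$, then it returns $(R,R)$.
\item[(C2)] If $|R|>1$ and $c=0$, then it is the solver in Lemma
  \ref{lem:blocks}, using the blocks and the matrix $E$ from Lemma
  \ref{lem:zero}, and using $\Cover$ and $\Finish$ as the routines.
\item[(C3)] If $|R|>1$ and $c>0$, then it partitions $R$ into at most
  $2D$ intervals, the \emph{pieces}, each of size at most
  $\max\{1,|R|/D\}$. It also partitions $R$ into at most $2w$
  intervals, the \emph{windows}, each of size at most
  $\max\{1,|R|/w\}$. Each window $W$ gives a partition of $R$ into at
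  most $2D+2$ intervals, namely, $W$ and the intervals $I$ that remain
  when $W$ is removed from the pieces. The procedure applies Lemma
  \ref{lem:product} to this partition, using
  $$\Solve(W,c,w^2)\qquad\text{and}\qquad
  \Solve(I,\lfloor c/2\rfloor,D).$$
  It then combines the results for all windows by Lemma
  \ref{lem:union}.
\end{itemize}
Squaring $w$ keeps the number of levels of case (C3) small, while the
pieces make the intervals shrink fast enough to pay for the branching.
Set
$$H=(\lfloor\log k\rfloor+2)(\lceil\log J\rceil+2),\qquad q=D^4,
\qquad\beta=q^Hb_0,\qquad p_j=1+4jq^H\beta,$$
where $b_0=k(k+1)D$, as before.

\begin{lemma}\label{lem:correct}
  Let $0\leq j\leq J$ and $1\leq|S|\leq2^j$, and assume that
  $\rank B\leq2h(J-j+1)$. Then $\Cover(S,B)$ is a $(\beta,p_j)$-cover
  routine and $\Finish(S)$ is a $p_j$-finishing routine. The rank
  hypotheses of Lemmas \ref{lem:union}, \ref{lem:product}, and
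  \ref{lem:blocks} hold wherever these procedures use those lemmas.
\end{lemma}

\begin{proof}
  We induct on $j$. The case $|S|=1$ is clear, so assume that
  $|S|>1$.

  We first consider the calls to $\Solve$ that belong to
  $\Cover(S,B)$. By (\ref{eq:boundary}), each matrix $B_R$ has rank at
  most $2h(J-j+2)\leq D-2h$. In case (C3), the matrix that Lemma
  \ref{lem:product} assigns to a part $I$ is $B_I$, up to the order of
  its rows. Since $\rank E\leq2h$ in case (C2), the rank hypotheses
  hold in both cases. The first call is in case (C3), so each call in
  case (C2) has $|R|\leq2^{j-1}$. The induction hypothesis therefore
  applies to the routines that such a call uses, and so the call is a
  $(\beta,b_0,p_{j-1}+\beta+b_0)$-solver. The same is clearly true in
  case (C1).

  We next check that the families in case (C3) cover
  $\mathcal{A}(R,c)$. Let $Y\in\mathcal{A}(R,c)$. Let $W$ be the first
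  window for which the initial interval $L$ of $R$ that ends with $W$
  has $\lambda_L(Y)>c/2$. If there is no such window, let $W$ be the
  last window. By Lemma \ref{lem:superadd}, we have
  $\lambda_W(Y)\leq c$, and $\lambda_I(Y)\leq c/2$ for each interval
  $I\subseteq R-W$. Thus, $Y$ is in the family that Lemma
  \ref{lem:product} yields for $W$.

  Consider a chain of nested calls to $\Solve$ that belong to
  $\Cover(S,B)$. After $\lfloor\log k\rfloor+2$ steps that halve $c$,
  we have $c=0$ and the chain ends. Each other step passes to a window
  and squares $w$. After $\lceil\log J\rceil$ consecutive steps of
  this kind, we have $w\geq n$, so all windows are singletons. It
  follows that the chain has at most $H$ steps.

  If the solvers that are called in case (C3) are $(a,b,p)$-solvers,
  then, as there are at most $3D$ parts, Lemmas \ref{lem:product} and
  \ref{lem:union} give a
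  $\bigl(3D^3a,\,6D^3b,\,p+12D^3(a+b)\bigr)$-solver. This is a
  $\bigl(qa,qb,p+q(a+b)\bigr)$-solver. By induction on $t$, a call
  below which each chain has at most $t$ steps is therefore a
  $$\bigl(q^t\beta,\ q^tb_0,\ p_{j-1}+2q^t(\beta+b_0)\bigr)
  \text{-solver}.$$
  So $\Solve(S,2k,D)$ is a $(q^H\beta,\beta,p_j)$-solver. If $Y$ is
  reachable in $\Gamma$, then $A[Y,S-Y]$ has at most $k$ distinct
  rows, so $\lambda_S(Y)\leq2k$, and so $(Y,Y)$ is feasible for the
  input $(\Gamma,\Gamma)$. Hence $P$, and so also $P'$, dominates $Y$.
  This proves the assertion about $\Cover$.

  Now consider $\Finish(S)$, and assume that $S$ is reachable in
  $\Gamma$. The set $X$ that $\Cover$ returns dominates $S$, so no
  vertex of $S-X$ has a neighbor in the other half of $S$. Thus,
  $\Gamma_{R_i,X}=\Gamma|_{R_i}=\Gamma_{R_i,S}$ for $i\in\{1,2\}$. By
  Lemma \ref{lem:context}, each $R_i$ is reachable in $\Gamma|_{R_i}$.
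  So $R_i$ has at most $k$ classes in that context and, by induction,
  its ordering has cost at most $p_{j-1}$. By Lemma \ref{lem:context}
  again, the ordering of $S$ has cost at most
  $\max\{p_j,\,\beta+k+p_{j-1}\}=p_j$.
\end{proof}

\begin{lemma}\label{lem:time}
  The procedure $\Finish(V)$ runs in time $n^{O(1)}$, where the
  exponent does not depend on $k$.
\end{lemma}

\begin{proof}
  Since $k\leq n$, the number $D$ is polynomial in $n$. There are
  never more than $n$ windows, so each call does a polynomial amount
  of work outside its recursive calls. Define the \emph{weight} of a
  call to be the number of calls in its recursion tree, where we
  identify a call to $\Cover$ with the call to $\Solve$ that it makes.
  We prove the following bounds for calls on a set of size $N\geq1$,
  in the order listed, by induction on $N$:
  \begin{enumerate}
  \item $\Solve(R,c,w)$ has weight at most $wD^9N^{12}$ if $c>0$,
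  \item $\Cover$ has weight at most $D^{10}N^{12}$,
  \item $\Finish$ has weight at most $D^{11}N^{12}$, and
  \item $\Solve(R,c,w)$ has weight at most $wD^{12}N^{12}$ for all
    $c$.
  \end{enumerate}
  These are clear if $N=1$, so let $N>1$.

  For (1), there are at most $2w$ windows, and for each of them Lemma
  \ref{lem:product} makes at most $3D(3D^2+2)^2\leq D^6$ calls. A call
  on a singleton has weight $1$. By (4) for smaller sets, any other
  call on a subset of a piece has weight at most
  $D\cdot D^{12}(N/D)^{12}=DN^{12}$. Since $w\geq D$, any other call
  on a window has weight at most
  $w^2D^{12}(N/w)^{12}\leq D^2N^{12}$. So the total is at most
  $1+2wD^8N^{12}$, which gives (1). Bound (2) is the case $w=D$.

  For (3), each half has size at most $2N/3$, so the weight is at most
  $$1+D^{10}N^{12}+2D^{11}(2N/3)^{12}\leq D^{11}N^{12}.$$
  For (4), we may assume that $c=0$. The sum of the twelfth powers of
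  the sizes of the blocks is at most $N^{12}$. So, by Lemma
  \ref{lem:blocks}, the weight is at most
  $$1+(D+2)D^{10}N^{12}+(D+1)D^{11}N^{12}\leq D^{13}N^{12}
  \leq wD^{12}N^{12}.$$
  The lemma follows from (3).
\end{proof}

\begin{thm}\label{thm:linear}
  There is a polynomial-time algorithm that, given $G$, finds a linear
  expression for $G$ that has at most
  $$(k\log n)^{O(\log k\,\log\log n)}$$
  labels whenever $k\geq2$ and $\nw(G)\leq k$. In particular, this
  bound holds if $\lcw(G)\leq k$.
\end{thm}

\begin{proof}
  Since $\nw(G)\leq n$, we need only consider $k\leq n$. For each $k$
  with $2\leq k\leq n$, apply Lemma \ref{lem:order}, and, if it yields
  a reference order, run $\Finish(V)$ on the zero context. Keep an
  ordering of least cost. By Lemma \ref{lem:time}, this takes
  polynomial time. If $\nw(G)\leq k$, then Lemma \ref{lem:correct}
  shows that the cost is at most $p_J=D^{O(H)}$. Now
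  $D=O(k^2\log^2n)$ and $H=O(\log k\,\log\log n)$, so Lemma
  \ref{lem:nw} completes the proof.
\end{proof}

\section{Clique-width}\label{section:cliquewidth}

By Lemma \ref{lem:nw}, if $\cw(G)\leq k$, then Theorem
\ref{thm:linear} gives $2^{O(\log^3(k\log n))}$ labels. The dependence
on $n$ matters only when $k$ is so small that the algorithm in Theorem
\ref{thm:fpt} takes polynomial time. This gives our main result.

\begin{thm}\label{thm:main}
  There is a polynomial-time algorithm that, given $G$, finds an
  expression for $G$ that has at most $2^{O(\log^3k)}$ labels whenever
  $k\geq2$ and $\cw(G)\leq k$.
\end{thm}

\begin{proof}
  Run the algorithm in Theorem \ref{thm:fpt} for each value of the
  parameter up to $(\log n)^{1/10}$, and also run the algorithm in
  Theorem \ref{thm:linear}. Of the expressions found, return one with
  the fewest labels. This takes polynomial time. If
  $k\leq(\log n)^{1/10}$, then we get at most $2k$ labels. Otherwise,
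  $\log n<k^{10}$, so $\nw(G)\leq k^{11}$ and
  $\log\log n\leq10\log k$. Theorem \ref{thm:linear} then gives
  $k^{O(\log^2k)}$ labels.
\end{proof}

\begin{cor}
  Clique-width can be approximated in polynomial time within a factor
  of $n/2^{\Omega((\log n)^{1/3})}$.
\end{cor}

\begin{proof}
  For a small enough constant $\varepsilon>0$ and all large $n$, if
  $\cw(G)\leq2^{\varepsilon(\log n)^{1/3}}$, then Theorem
  \ref{thm:main} gives at most $\sqrt n$ labels. Otherwise, an
  $n$-expression achieves the stated factor.
\end{proof}

To close, we show that a larger search in case (C3) gives fewer
labels.

\begin{thm}\label{thm:tradeoff}
  Given $G$ and integers $2\leq m\leq k\leq n$, in time
  $n^{O(m\log_mk\,\log n)}$ one can either conclude that $\cw(G)>k$ or
  find an expression for $G$ with $k^{O(\log_mk)}$ labels.
\end{thm}

\begin{proof}
  By Theorem \ref{thm:fpt}, we may assume that $\log n<k^{10}$. Use
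  the procedures in Section \ref{section:linear} with
  $k_1=\min\{n,k^{11}\}$ in place of $k$, so $D=k^{O(1)}$, but change
  case (C3) as follows. Consider all partitions of $R$ into at most
  $2m$ intervals, each of size at most $\lceil|R|/2\rceil$. Apply
  Lemma \ref{lem:product} to each, using $\lfloor c/m\rfloor$ in place
  of $c$ for all parts, and combine the results by Lemma
  \ref{lem:union}. The parameter $w$ is not used.

  To see that these families cover $\mathcal{A}(R,c)$, let
  $\lambda_R(Y)\leq c$. For as long as possible, remove from what
  remains of $R$ the shortest initial interval $I$ with
  $\lambda_I(Y)>c/m$. By Lemma \ref{lem:superadd}, this happens at
  most $m-1$ times. Split the last vertex off each removed interval.
  Together with the remainder, this partitions $R$ into at most $2m-1$
  intervals $I$, each with $\lambda_I(Y)\leq c/m$. One more cut, at
  the middle of $R$, gives a partition of the required kind.

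  Since $2m\leq3D$, the proof of Lemma \ref{lem:correct} now applies
  with $H=\lfloor\log_m(2k_1)\rfloor+1$, which is $O(\log_mk)$. If
  $\cw(G)\leq k$, then $\nw(G)\leq k_1$, so we get an ordering of cost
  at most $p_J=k^{O(\log_mk)}$, and Lemma \ref{lem:nw} gives the
  expression. If we get no such ordering, then $\cw(G)>k$. The
  recursion has depth $O(H\log n)$ and each call directly makes
  $n^{O(m)}$ calls, which gives the running time.
\end{proof}

Taking $m=2$ gives $2^{O(\log^2k)}$ labels in time
$n^{O(\log k\,\log n)}$. For fixed $\delta\in(0,1]$, taking
$m=\lceil k^\delta\rceil$ gives $k^{O(1/\delta)}$ labels in time
$n^{O(k^\delta\log n)}$.

\end{document}
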